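\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\lie}{\mathcal L}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\at}{\operatorname{at}}
\newcommand{\rk}{\operatorname{rk}}
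\newcommand{\sgn}{\eta}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[A degree formula for Calabi-Yau categories]{The BCOV degree formula and Noether's formula for families of Calabi-Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bershadsky-Cecotti-Ooguri-Vafa relation between the degrees of the Hodge bundles for every family of smooth proper connected Calabi-Yau categories over a complete curve in characteristic zero. The categories need not come from varieties. In place of the Riemann-Roch theorem, the proof uses the Cartan homotopy formula and the noncommutative calculus of the symmetric square of the family. As an application, a two-dimensional Calabi-Yau category with vanishing first Hochschild cohomology has the Hochschild cohomology of a K3 surface as soon as it belongs to a complete family whose Hodge line bundle has nonzero degree. We also obtain an obstruction to complete families in dimension three.
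\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Hodge bundles of a family of Calabi-Yau manifolds are not independent of each other. If $f: X \to S$ is a smooth projective family of $d$-dimensional manifolds with trivial canonical bundle over a complete curve, and $\chi$ is the Euler number of a fibre, then
\begin{equation}
\label{classical}
12 \sum_{p,q} (-1)^{p+q}\, p \, \deg R^q f_* \Omega^p_{X/S} \;=\; \chi \cdot \deg f_* \Omega^d_{X/S}.
\end{equation}
This is the topological content of the genus one holomorphic anomaly equation of Bershadsky, Cecotti, Ooguri, and Vafa \cite{BCOV}. It is proved with the Grothendieck-Riemann-Roch theorem; see \cite{FanLu, EFM} for its metric and functorial refinements. For K3 surfaces it reflects Noether's formula $\chi = 24$.

\subsection{Aims and objectives}

Both sides of \eqref{classical} can be expressed through Hochschild homology, so the relation makes sense for a family of smooth proper Calabi-Yau categories. It is expected to hold there, since the topological string should depend on the category alone \cite{Cos1, Cos2, KonSoi, CalTu}. The usual proof does not carry over: a category has no tangent bundle, hence no Chern classes and no Todd class, and no evident source for the number $12$. To our knowledge, the relation has so far been available only when the family is given by varieties or orbifolds, or can be compared with such a family. The aim of this article is to prove it in general.

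The same difficulty lies behind a more familiar question. The known connected Calabi-Yau categories of dimension two have the Hochschild homology of a K3 or of an abelian surface (see \cite{Kuz, Per} for the examples), and it is not known whether this is forced. In other words, there is no noncommutative Noether formula. We obtain this formula for categories that vary in a suitable complete family. We do \emph{not} prove it for an individual category, and that question remains open.

\subsection{The degree formula}

Let $S$ be a smooth projective curve in characteristic zero, and let $\cA$ be a family over $S$ of smooth proper connected Calabi-Yau dg algebras of dimension $d$ (Definitions \ref{family} and \ref{cyfamily}). Its Hochschild homology sheaves $\HH_n$ are vector bundles, and $\lambda := \HH_d$ is a line bundle, the \emph{Hodge line bundle}. Put $\chi := \sum_n (-1)^n \rk \HH_n$. In \S\ref{secformula} we prove:

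\begin{theorem}
\label{main}
For every such family,
\begin{equation}
\label{mainformula}
12 \sum_{n > 0} (-1)^n \, n \, \deg \HH_n \;=\; \chi \cdot \deg \lambda .
\end{equation}
\end{theorem}

\subsection{The calculus of the symmetric square}

The proof has two parts. In \S\ref{secatiyah}, the Cartan homotopy formula identifies the Atiyah class of the Hochschild complex with the commutator of the Connes operator $B$ and the cap product with the Kodaira-Spencer class. This is a derived version of the identity underlying Getzler's Gauss-Manin connection \cite{Get}, and it turns degrees into traces. Although $B$ vanishes on homology sheaves, it need not vanish as a morphism in the derived category of $S$, and this is what the traces measure.

In \S\ref{secsquare} and \S\ref{secformula} we compare these traces by means of the symmetric square $(\cA \otimes \cA) \rtimes \mathbb Z/2$. Its Hochschild cohomology contains a distinguished class $\delta$ in the twisted sector. As $B$ is an operator of second order with respect to cap products, its value on $\delta^3$ is determined by its values on lower powers. The number $12$ appears as $3 \cdot 2 \cdot 2$: a binomial coefficient, the two tensor factors, and the doubling of the Kodaira-Spencer class in the twisted sector.

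The resulting identity is a form of the \emph{$1/12$-axiom} of Losev and Shadrin \cite{LosSha}, which in a topological conformal field theory comes from the mapping class group of a torus with one boundary circle. Our argument mimics the description of that torus as a double cover of a disc with three branch points, but it needs no field theory. The formulas for $\delta^2$ and $\delta^3$ are analogues of those of Lehn and Sorger \cite{LehSor} for Hilbert schemes of points.

\subsection{Applications and examples}

In \S\ref{secexamples} we deduce:

\begin{theorem}
\label{noether}
Let $A$ be a smooth proper connected Calabi-Yau dg algebra of dimension two with $\HH^1(A) = 0$. Suppose that $A$ is a fibre of a Calabi-Yau family over a complete curve with $\deg \lambda \neq 0$. Then $\dim \HH_*(A) = 24$, and $\HH^*(A)$ is isomorphic to the Hochschild cohomology algebra of a K3 surface.
\end{theorem}

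For semiorthogonal components of smooth projective families, the condition on $\lambda$ just says that the period map is not constant. In this setting we also extend to categories a theorem of Fang and Lu \cite{FanLu} on Calabi-Yau threefolds with $\chi > -24$.

\section{Preliminaries}

Throughout, $k$ is an algebraically closed field of characteristic zero, $S$ is a smooth connected projective curve over $k$, and $\Omega := \Omega^1_{S/k}$. Unadorned tensor products of sheaves are over $\cO = \cO_S$.

\subsection{Traces and Atiyah classes}
\label{conventions}

Let $D(S)$ be the derived category of $\cO$-modules, with its derived tensor product. The groups $\Ext^i$ between coherent sheaves on $S$ vanish for $i \geq 2$. Hence every perfect complex is isomorphic to the sum of its shifted homology sheaves. Once such a \emph{splitting} is chosen, morphisms can be written as matrices.

If $M$ is perfect, a morphism $f: M \to M \otimes \Omega[1]$ has a trace $\tr f \in H^1(S,\Omega) = k$, which is the sum of the traces of its diagonal entries. The Atiyah class $\at(M): M \to M \otimes \Omega[1]$ is natural in $M$. We normalise it so that
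\[
\tr \at(F[n]) = (-1)^n \deg F
\]
for a vector bundle $F$.

An \emph{even line} is an object $\Lambda = L[2j]$ with $L$ a line bundle. The symmetry of $\Lambda \otimes \Lambda$ is the identity, and tensoring with $\Lambda$ does not change traces. We therefore usually omit even lines from the notation, and call a morphism $\Lambda \to M$ an \emph{even element} of $M$. A formula containing a variable, such as ``$y \in M$'', stands for an identity between morphisms with source $M$.

\subsection{Families and their calculus}

\begin{definition}
\label{family}
A \emph{family} over $S$ is a quasi-coherent sheaf $\cA$ of $\mathbb Z$-graded dg $\cO$-algebras which is smooth and proper. This means that for every affine open $U$, the dg algebra $\cA(U)$ is perfect both over $\cO(U)$ and as a bimodule over itself relative to $\cO(U)$.
\end{definition}

By the existence of compact generators \cite{Toe}, this is the same as studying smooth proper $S$-linear categories. We only consider $\cA$ up to quasi-isomorphism.

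Fix a very ample line bundle $\cO(1)$ and two sections without common zeros. Their non-vanishing loci $U_0$ and $U_1$ form an affine cover of $S$, and each section defines a connection on $\cO(j)|_{U_i}$ for every $j$. We call $\cA$ a \emph{model} if its underlying graded module is a direct sum of shifts of sheaves $\cO(j)$, one summand being $\cO \cdot 1$, and if it is equipped with connections $\nabla_i$ over $U_i$ that are derivations of the product. These need not commute with the differential.

\begin{lem}
Every family is quasi-isomorphic to a model.
\end{lem}

\begin{proof}
Every quasi-coherent sheaf on $S$ is a quotient of a sum of sheaves $\cO(j)$. Let $F_0$ be the tensor algebra, with zero differential, on such a sum that surjects onto the cycles of $\cA$. Given $F_m \to \cA$, consider the sheaf of pairs $(z,a)$ in which $z$ is a cycle of $F_m$ whose image is $da$. Cover it by a sum of sheaves $\cO(j)$, and adjoin these freely as generators with differential $z$ and image $a$. This defines $F_{m+1} \to \cA$. The union of the $F_m$ is quasi-isomorphic to $\cA$. As a graded algebra it is a tensor algebra on a sum of shifted sheaves $\cO(j)$, so the connections on the generators extend to derivations.
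\end{proof}

From now on families are given by models. Let $\cE = \cE(\cA)$ and $\cH = \cH(\cA)$ be the normalised Hochschild chain and cochain complexes of $\cA$ relative to $\cO$, regarded as complexes of sheaves. Over an affine open set the terms of $\cA$ are projective modules over a Dedekind domain, so these complexes compute the derived invariants. Since $\cA$ is smooth and proper, they are perfect and commute with derived base change. Write
\[
\HH_n := H^{-n}(\cE), \qquad \HH^n := H^n(\cH),
\]
and let $B: \cE[1] \to \cE$ be the Connes operator. We use the following part of the relative degeneration theorem.

\begin{theorem}[Kaledin \cite{Kal}, Mathew \cite{Mat}]
\label{degeneration}
For every family, the sheaves $\HH_n$ are vector bundles and the maps $\HH_n \to \HH_{n+1}$ induced by $B$ are zero.
\end{theorem}

We also need the basic identities of noncommutative calculus. They involve the cup product $\mu$, the Gerstenhaber bracket, the cap product $\iota_a x = a \cdot x$, and the Lie derivative $\lie_a$.

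\begin{theorem}[\cite{Rin, Get, Tsy}]
\label{calculus}
The cup and cap products make $\cH$ a commutative algebra in $D(S)$ and $\cE$ a module over it. For even elements $a, b$ of $\cH$ one has in $D(S)$
\begin{align}
\label{cartan}
\lie_a &= \pm\, (B \iota_a - \iota_a B), \\
\label{mixed}
\lie_a \iota_b - \iota_b \lie_a &= \pm\, \iota_{\{a,b\}},
\end{align}
where the signs depend only on conventions.
\end{theorem}

These identities are often stated on homology only. In the cited references they are obtained for dg algebras from homotopies given by universal multilinear formulas in the cochains and chains; see also \cite[\S5.2]{Kow} for the operadic form of the homotopy in \eqref{cartan}. The formulas commute with localisation, so they are homotopies of complexes of sheaves and give identities in $D(S)$.

Since $\iota_{\{a,a\}}$ commutes with $\iota_a$, Eqs.~\eqref{cartan} and \eqref{mixed} imply that $B$ is of second order:
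\begin{equation}
\label{secondorder}
B\iota_a^3 - 3\,\iota_a B \iota_a^2 + 3\,\iota_a^2 B \iota_a - \iota_a^3 B = 0
\end{equation}
for every even element $a$ of $\cH$.

\subsection{Calabi-Yau families}
\label{seccy}

For a smooth proper dg $k$-algebra $A$, let $A^! := \mathrm{RHom}_{A^{\rm e}}(A, A^{\rm e})$. This bimodule is inverse to the Serre bimodule $\Hom_k(A,k)$, see \cite{Shk}.

\begin{definition}
\label{cyfamily}
The dg algebra $A$ is \emph{Calabi-Yau of dimension $d$} if $A^![d] \simeq A$ as bimodules. It is \emph{connected} if $\HH^0(A) = k$ and $\HH^n(A) = 0$ for $n < 0$. A \emph{Calabi-Yau family of dimension $d$} is a family all of whose fibres over closed points are connected and Calabi-Yau of dimension $d$.
\end{definition}

The vanishing in negative degrees is in fact automatic, by a theorem of Brav, Gao, and Wang \cite[Thm.~1.1]{BGW}.

An isomorphism $A^![d] \to A$ is a class in $\HH_d(A)$. Cap product with this class gives isomorphisms
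\begin{equation}
\label{vdb}
\HH^j(A,M) \xrightarrow{\ \sim\ } \HH_{d-j}(A,M)
\end{equation}
for all bimodules $M$, see \cite{VdB}. Conversely, if a class has this property, the case $M = A^{\rm e}$ shows that it is an isomorphism $A^![d] \to A$. Moreover, $A^{\rm e}$ is Calabi-Yau of dimension $2d$. Serre duality for the $A^{\rm e}$-module $A$ then shows, for connected $A$, that $\HH^*(A)$ lies in degrees $0, \ldots, 2d$, that $\HH^{2d}(A)$ is a line, and that the products $\HH^j(A) \otimes \HH^{2d-j}(A) \to \HH^{2d}(A)$ are perfect pairings.

Now let $\cA$ be a Calabi-Yau family. By Theorem \ref{degeneration}, the sheaves $\HH_n$ commute with passage to fibres. Thus $\HH_n = 0$ for $|n| > d$, and $\lambda := \HH_d$ is a line bundle. Truncation gives the \emph{volume element} $\omega: \lambda[d] \to \cE$. The morphism
\begin{equation}
\label{free}
\cH \otimes \lambda[d] \longrightarrow \cE, \qquad a \longmapsto a \cdot \omega,
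\end{equation}
is an isomorphism because it is one on each fibre. Put $N := \HH^{2d}[-2d]$, an even line, and let $\ve: \cH \to N$ be the truncation. The symmetric pairing $\ve\mu: \cH \otimes \cH \to N$ is perfect, again by looking at fibres.

Let $\gamma: N \to \cH \otimes \cH$ be the corresponding copairing, which is symmetric too. The zigzag identities give
\begin{equation}
\label{copairing}
(\ve \otimes \ve)(y \gamma) = \ve\mu(y), \qquad y \in \cH \otimes \cH.
\end{equation}
This property characterises $\gamma$, since the pairing on $\cH \otimes \cH$ is perfect. For $f: \cH \to \cH \otimes \Omega[1]$, the definition of traces and \eqref{free} give
\begin{equation}
\label{traces}
\ve\mu\big((f \otimes 1)\gamma\big) = \tr f, \qquad \ve\mu(\gamma) = (-1)^d \chi .
\end{equation}

\section{The Atiyah class of the Hochschild complex}
\label{secatiyah}

In this section $\cA$ is any family, with differential $d_\cA$. The operators
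\[
\varphi_i := [\nabla_i, d_\cA] \ \text{ on } U_i, \qquad \psi := \nabla_1 - \nabla_0 \ \text{ on } U_0 \cap U_1
\]
are $\cO$-linear derivations $\cA \to \cA \otimes \Omega$ of degrees $1$ and $0$. They satisfy $[d_\cA, \varphi_i] = 0$ and $\varphi_1 - \varphi_0 = [\psi, d_\cA]$. Regarded as Hochschild cochains, they form a \v Cech cocycle of total degree two with values in $\cH \otimes \Omega$. Its class is the \emph{Kodaira-Spencer class}, an even element
\[
\kappa: \Omega^{-1}[-2] \longrightarrow \cH .
\]

\begin{prop}
\label{atiyah}
There is a sign $\sgn = \pm 1$, the same for all families, such that
\[
\at(\cE) = \sgn\, (B\iota_\kappa - \iota_\kappa B).
\]
\end{prop}

\begin{proof}
By the Leibniz rule, $\nabla_i$ induces a connection on the graded module $\cE|_{U_i}$. Up to a universal sign, the Atiyah class is represented by the \v Cech cocycle formed by the commutators $[\nabla_i, b]$ with the Hochschild differential $b$ and by the difference $\nabla_1 - \nabla_0$.

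As $\nabla_i$ is a derivation, it commutes with the part of $b$ that involves the product of $\cA$. Hence $[\nabla_i, b]$ and $\nabla_1 - \nabla_0$ act by applying $\varphi_i$ and $\psi$, respectively, to each tensor factor in turn. These operators are the Lie derivatives along $\varphi_i$ and $\psi$. So $\at(\cE) = \pm \lie_\kappa$, and \eqref{cartan} finishes the proof.
\end{proof}

\begin{corollary}
\label{tracedegree}
For every family,
\[
\tr(\iota_\kappa B) = \frac{\sgn}{2} \sum_{n \in \mathbb Z} (-1)^n\, n \deg \HH_n .
\]
\end{corollary}

\begin{proof}
Choose a splitting $\cE \simeq \bigoplus_n \HH_n[n]$. The entry of $B$ from the $n$-th to the $m$-th summand lies in $\Ext^{m-n-1}(\HH_n, \HH_m)$. It can be nonzero only for $m = n+1$ or $m = n+2$. For $m = n+1$ it is the map induced on homology sheaves, which vanishes by Theorem \ref{degeneration}. So $B$ maps the $n$-th summand into the $(n+2)$-nd.

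Let $s_n$ be the trace of the $n$-th diagonal entry of $\iota_\kappa B$. Since $\iota_\kappa$ has even degree, cyclicity of the trace shows that the $n$-th diagonal entry of $B \iota_\kappa$ has trace $s_{n-2}$. By naturality, the $n$-th diagonal entry of $\at(\cE)$ is $\at(\HH_n[n])$. Proposition \ref{atiyah} therefore gives
\[
(-1)^n \deg \HH_n = \sgn\,(s_{n-2} - s_n).
\]
Multiply by $n$, sum over $n$, and use $\sum_n n (s_{n-2} - s_n) = 2 \sum_n s_n$.
\end{proof}

\section{The calculus of the symmetric square}
\label{secsquare}

In this section $\cA$ is a Calabi-Yau family of \emph{even} dimension $d > 0$. Let $G = \{1, \tau\}$ act on $\cP := \cA \otimes \cA$ by exchanging the factors, with the Koszul sign, and put
\[
\cD := \cP \rtimes G = \cP \oplus \cP\tau .
\]
This is a model, with connections $\nabla_i \otimes 1 + 1 \otimes \nabla_i$ on both summands. It is proper. It is also smooth: as $2$ is invertible, the bimodule $\cD$ is a direct summand of $\cD \otimes_\cP \cD$, and the latter is perfect because $\cP$ is smooth.

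The $G$-grading of $\cD$ induces decompositions
\[
\cH(\cD) = \cH^+ \oplus \cH^-, \qquad \cE(\cD) = \cE^+ \oplus \cE^-
\]
into untwisted and twisted sectors. Cup and cap products are graded with respect to these, and $B$ preserves $\cE^+$ and $\cE^-$.

\subsection{The two sectors}

The additive part of the next lemma is well known; see \cite{GetJon} for crossed products and \cite{ABL} for symmetric powers of dg categories. Invariants under $G$ are direct summands in $D(S)$.

\begin{lem}
\label{sectors}
The following hold in $D(S)$.
\begin{enumerate}
\item[(i)] There are compatible isomorphisms of algebras $\cH^+ \simeq (\cH \otimes \cH)^G$ and of modules $\cE^+ \simeq (\cE \otimes \cE)^G$. The second one takes $B$ to $B \otimes 1 + 1 \otimes B$.
\item[(ii)] There is an isomorphism $\cE^- \simeq \cE$ under which $y \in \cH^+$ acts as $\mu(y) \in \cH$.
\item[(iii)] The Kodaira-Spencer class of $\cD$ is $\kappa \otimes 1 + 1 \otimes \kappa$, an even element of $\cH^+$.
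\item[(iv)] $\cD$ is a Calabi-Yau family of dimension $2d$, with volume element $\omega_\cD := \omega \otimes \omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C_\bullet$ and $C^\bullet$ for Hochschild complexes with coefficients, and let $j: \cP \to \cD$ be the inclusion. Since $|G|$ is invertible, for every $\cD$-bimodule $M$ the map $j$ induces isomorphisms
\begin{equation}
\label{descent}
j_*: C_\bullet(\cP, M)^G \xrightarrow{\ \sim\ } C_\bullet(\cD, M), \qquad
j^*: C^\bullet(\cD, M) \xrightarrow{\ \sim\ } C^\bullet(\cP, M)^G .
\end{equation}
The map $j^*$ respects cup products, and $a \cdot j_*x = j_*(j^*a \cdot x)$. We apply this to $M = \cP \oplus \cP\tau$.

(i) On the untwisted part, $j_*$ is induced by a morphism of dg algebras, so it commutes with $B$. It remains to use the K\"unneth isomorphisms for $\cP = \cA \otimes \cA$. They are $G$-equivariant and respect cup and cap products. On chains the isomorphism is the shuffle map, which intertwines $B \otimes 1 + 1 \otimes B$ with $B$ up to the natural homotopy given by cyclic shuffles \cite[\S4.3]{Lod}.

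(ii) For $\cA$-bimodules $M_1$ and $M_2$, the factor $\tau$ glues the right action on each of them to the left action on the other. This gives an isomorphism
\[
(M_1 \boxtimes M_2) \otimes^{\mathbb L}_{\cP^{\rm e}} \cP\tau \;\simeq\; C_\bullet\big(\cA, M_1 \otimes^{\mathbb L}_\cA M_2\big),
\]
natural in both variables. For $M_1 = M_2 = \cA$ it reads $C_\bullet(\cP, \cP\tau) \simeq \cE$. By naturality, $a \otimes b \in \cH \otimes \cH$ acts through the endomorphism $a \otimes_\cA b$ of $\cA \otimes^{\mathbb L}_\cA \cA = \cA$, which is the cup product $ab$.

Finally, $\tau$ acts as the identity on $C_\bullet(\cP, \cP\tau)$ in $D(S)$. Indeed, this is the complex of a paracyclic module, and its extra operator $B'$ satisfies $bB' + B'b = 1 - \tau$, see \cite{GetJon}. So passing to invariants changes nothing.

(iii) The \v Cech cocycle of $\cD$ consists of derivations that vanish on $G$ and restrict to $\varphi_i \otimes 1 + 1 \otimes \varphi_i$ and $\psi \otimes 1 + 1 \otimes \psi$ on $\cP$.

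(iv) Let $P$ and $D$ be the fibres of $\cP$ and $\cD$ at a closed point. Cap product with $\omega \otimes \omega$ gives the isomorphisms \eqref{vdb} for $P$, in dimension $2d$. This class is $G$-invariant because $d$ is even. Taking invariants and using \eqref{descent}, we see that its image in $\HH_{2d}(D)$ gives the isomorphisms \eqref{vdb} for $D$. So $D$ is Calabi-Yau of dimension $2d$. By (i), (ii), and $d < 2d$, the Hochschild homology of $D$ vanishes above degree $2d$ and is spanned by $\omega \otimes \omega$ in that degree. Hence $D$ is connected.
\end{proof}

\subsection{The twisted class and its square}

Let $\omega^-: \lambda[d] \to \cE^-$ correspond to $\omega$ under Lemma \ref{sectors}(ii). By \eqref{free} for $\cD$, there is a unique isomorphism
\[
\sigma: \cH \otimes \lambda^{-1}[-d] \xrightarrow{\ \sim\ } \cH^- \qquad \text{with} \qquad \sigma(a) \cdot \omega_\cD = a \cdot \omega^- .
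\]
Define the even element
\[
\delta := \sigma(1): \lambda^{-1}[-d] \longrightarrow \cH^- .
\]
Then $\delta \cdot \omega_\cD = \omega^-$, and Lemma \ref{sectors}(ii) gives
\begin{equation}
\label{absorb}
y\,\delta = \sigma(\mu(y)), \qquad y \in \cH^+ .
\end{equation}

\begin{prop}
\label{square}
There is an isomorphism $\HH^{2d} \simeq \lambda^{-2}$ under which $\delta^2 = \gamma$.
\end{prop}

\begin{proof}
The cohomology of $\cH^-$ lies in degrees $d, \ldots, 3d$. So the top cohomology sheaf of $\cH(\cD)$, in degree $4d$, belongs to $\cH^+$ and equals $(\HH^{2d})^{\otimes 2}$. The truncation $\ve_\cD$ onto it is $\ve \otimes \ve$ on $\cH^+$ and zero on $\cH^-$. Consider the morphism
\[
\cH \otimes \lambda^{-2}[-2d] \longrightarrow N \otimes N, \qquad a \longmapsto \ve_\cD\big(\delta\, \sigma(a)\big).
\]
Its target is a sheaf placed in degree $4d$, the top degree of the source. It therefore factors uniquely through $\ve$, by a map of line bundles
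\[
z: \HH^{2d} \otimes \lambda^{-2} \longrightarrow (\HH^{2d})^{\otimes 2}.
\]

On each fibre, $\delta$ is a nonzero class of degree $d$. By Poincar\'e duality for the fibre of $\cD$, it has nonzero product with some class of degree $3d$. This class may be taken in the twisted sector, so it is of the form $\sigma(a)$ with $a$ of degree $2d$. Thus $z$ vanishes nowhere, and we use it to identify $\lambda^{-2}$ with $\HH^{2d}$.

With this identification, \eqref{absorb} gives
\[
(\ve \otimes \ve)(y\,\delta^2) = \ve_\cD\big(\delta\,\sigma(\mu(y))\big) = \ve\mu(y), \qquad y \in (\cH \otimes \cH)^G .
\]
The two outer expressions are defined for all $y \in \cH \otimes \cH$. Neither changes when $y$ is symmetrised, because $\delta^2$, $\ve \otimes \ve$, and $\mu$ are symmetric. So they agree for all $y$, and \eqref{copairing} gives $\delta^2 = \gamma$.
\end{proof}

\section{The degree formula}
\label{secformula}

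\subsection{The second order identity}

We keep the assumptions of \S\ref{secsquare}. Let $B^-$ be the Connes operator of $\cD$ on $\cE^- \simeq \cE$. Using \eqref{free}, transport $B$ and $B^-$ to morphisms $\Delta, \Delta^-: \cH[1] \to \cH$, so that
\[
B(a \cdot \omega) = \Delta(a) \cdot \omega, \qquad B^-(a \cdot \omega^-) = \Delta^-(a) \cdot \omega^- .
\]
We shall not need a direct comparison of $\Delta^-$ with $\Delta$.

\begin{prop}
\label{six}
One has $\Delta^-(\mu(\gamma)) = 6\,\mu\big((\Delta \otimes 1)\gamma\big)$.
\end{prop}

\begin{proof}
Apply \eqref{secondorder} for the family $\cD$ and the element $\delta$ to $\omega_\cD$. The morphism $B\omega_\cD$ goes from a sheaf in homological degree $2d+1$ to a complex with no homology above degree $2d$, so it vanishes. Likewise $B(\delta \cdot \omega_\cD) = B^-\omega^-$ vanishes, because $\cE^-$ has no homology above degree $d$. Hence
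\begin{equation}
\label{cubic}
B(\delta^3 \cdot \omega_\cD) = 3\,\delta \cdot B(\delta^2 \cdot \omega_\cD).
\end{equation}

By Proposition \ref{square} and \eqref{absorb}, we have $\delta^3 \cdot \omega_\cD = \mu(\gamma) \cdot \omega^-$. So the left-hand side of \eqref{cubic} is $\Delta^-(\mu(\gamma)) \cdot \omega^-$. By Lemma \ref{sectors}(i),
\[
B(\delta^2 \cdot \omega_\cD) = y \cdot \omega_\cD, \qquad \text{where } y := (\Delta \otimes 1 + 1 \otimes \Delta)\gamma
\]
takes values in $(\cH \otimes \cH)^G$. By \eqref{absorb} again, the right-hand side of \eqref{cubic} is $3\,\mu(y) \cdot \omega^-$. Since $\gamma$ is symmetric and $\mu$ is commutative, $\mu(y) = 2\,\mu((\Delta \otimes 1)\gamma)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Assume first that $d$ is even and positive. Multiply the identity of Proposition \ref{six} by $\kappa$ and apply $\ve$. By \eqref{traces} and Corollary \ref{tracedegree}, the result is
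\begin{equation}
\label{paired}
\ve\big(\kappa\,\Delta^-(\mu(\gamma))\big) \;=\; 6 \tr(\iota_\kappa B) \;=\; 3\sgn \sum_{n \in \mathbb Z} (-1)^n\, n \deg \HH_n .
\end{equation}

To compute the left-hand side, choose a splitting of $\cE$, and hence of $\cH$. The morphism $\cH \to N \otimes \Omega[1]$, $a \mapsto \ve(\kappa\,\Delta^-(a))$, has two possible entries. The first lies in $\Hom(\HH^{2d-1}, \HH^{2d} \otimes \Omega)$. It is the map induced on cohomology sheaves, so it vanishes by Theorem \ref{degeneration} for $\cD$. The second is an element
\[
\beta \in \Ext^1(\HH^{2d}, \HH^{2d} \otimes \Omega) = k .
\]
Thus the morphism equals $\beta\ve$, and by \eqref{traces} the left-hand side of \eqref{paired} is $\beta\chi$.

In terms of $\cE$, the number $\beta$ is the trace of the diagonal entry of $\iota_\kappa B^-$ on the lowest summand $\HH_{-d}[-d]$. By Lemma \ref{sectors}(ii) and (iii), the Kodaira-Spencer class of $\cD$ acts on $\cE^- \simeq \cE$ as $2\iota_\kappa$. So Proposition \ref{atiyah} for $\cD$, restricted to $\cE^-$, says that
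\[
\at(\cE) = 2\sgn\,(B^-\iota_\kappa - \iota_\kappa B^-).
\]
The restriction of $\iota_\kappa$ to the lowest summand has entries in $\Ext^{m+d+2}(\HH_{-d}, \HH_m \otimes \Omega)$ with $m \geq -d$, so it is zero. Taking the trace of the lowest diagonal entry gives
\[
\deg \HH_{-d} = -2\sgn\beta .
\]
By \eqref{free} and Proposition \ref{square}, we have $\HH_{-d} \simeq \HH^{2d} \otimes \lambda \simeq \lambda^{-1}$. Hence $\beta = \frac{\sgn}{2} \deg \lambda$, and \eqref{paired} becomes
\begin{equation}
\label{symmetricform}
\chi \cdot \deg \lambda = 6 \sum_{n \in \mathbb Z} (-1)^n\, n \deg \HH_n .
\end{equation}

Now let $d$ be arbitrary; note that $d \geq 0$ by \S\ref{seccy}. Let $Y$ be a K3 surface if $d$ is even, and a smooth quintic threefold if $d$ is odd. Let $E$ be a dg algebra with $\Perf(E) \simeq \Perf(Y)$. Its Hochschild homology has Euler characteristic $\chi_Y = 24$ or $\chi_Y = -200$, and $\dim \HH_j(E) = \dim \HH_{-j}(E)$.

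The family $\cA' := \cA \otimes_k E$ is Calabi-Yau of even positive dimension. By the K\"unneth formula, it has the same Hodge line bundle and the same top Hochschild cohomology sheaf as $\cA$, and its Euler characteristic is $\chi\chi_Y$. Since $\sum_j (-1)^j j \dim \HH_j(E) = 0$, we also have
\[
\sum_n (-1)^n\, n \deg \HH_n(\cA') = \chi_Y \sum_n (-1)^n\, n \deg \HH_n(\cA).
\]
Dividing \eqref{symmetricform} for $\cA'$ by $\chi_Y$ proves \eqref{symmetricform} for $\cA$. Proposition \ref{square} for $\cA'$ shows that $\HH^{2d} \simeq \lambda^{-2}$ holds for $\cA$ as well.

Finally, Poincar\'e duality and \eqref{free} give
\[
\HH_{-n} \simeq \HH^{d+n} \otimes \lambda \simeq (\HH^{d-n})^\vee \otimes \lambda^{-1} \simeq (\HH_n)^\vee .
\]
So the terms with indices $n$ and $-n$ in \eqref{symmetricform} are equal, and \eqref{mainformula} follows. \qed

\begin{rem}
Let the base be a smooth complex projective variety $T$ of any dimension. Pulling the family back to the normalisations of curves in $T$ shows that
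\[
12 \sum_{n>0} (-1)^n\, n\, c_1(\HH_n) - \chi\, c_1(\lambda)
\]
is numerically trivial. As it is a divisor class, it vanishes in $H^2(T,\mathbb Q)$.
\end{rem}

\section{Applications and examples}
\label{secexamples}

\subsection{Noether's formula}

\begin{proof}[Proof of Theorem \ref{noether}]
By \eqref{vdb} we have $\HH_1(A) \simeq \HH^1(A) = 0$. So the vector bundle $\HH_1$ and its dual $\HH_{-1}$ are zero, and \eqref{mainformula} reads
\[
24 \deg \lambda = \chi \deg \lambda .
\]
Thus $\chi = 24$. It follows that $\HH^*(A)$ has dimensions $1, 22, 1$ in degrees $0, 2, 4$ and vanishes otherwise. By Poincar\'e duality, its product is determined by a nondegenerate quadratic form on $\HH^2(A)$. Over $k$ there is only one such form of rank $22$, and the same description applies to a K3 surface.
\end{proof}

\begin{rem}
If $\deg \lambda = 0$, the formula says nothing about $\chi$. So for a hypothetical connected Calabi-Yau category of dimension two with $\HH^1 = 0$ and $\chi \neq 24$, we prove only that the Hodge line bundle has degree zero in every complete family through it.
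\end{rem}

\subsection{Semiorthogonal components of smooth projective families}

Let $k = \mathbb C$, let $f: X \to S$ be smooth and projective, and let $\cC \subset \Perf(X)$ be an $S$-linear admissible subcategory whose fibres are connected and Calabi-Yau of dimension $d$. The relative endomorphism algebra of a generator of $\cC$, computed with a \v Cech complex, is a Calabi-Yau family in our sense.

The bundles $\HH_n$ are then the Hodge bundles of polarisable variations of Hodge structure $V_0$ and $V_1$, for $n$ even and odd respectively; compare \cite[\S5]{Per}. To see this, note that the projection onto $\cC$ has a kernel on $X \times_S X$. Its Mukai vector defines idempotent endomorphisms of the polarisable variations
\[
\bigoplus_j R^{2j} f_* \mathbb Q(j) \qquad \text{and} \qquad \bigoplus_j R^{2j+1} f_* \mathbb Q(j),
\]
and $V_0$, $V_1$ are their images. The Hochschild-Kostant-Rosenberg isomorphism, twisted by the square root of the Todd class, identifies $\HH_n(X/S)$ with $\bigoplus_q R^q f_* \Omega^{q+n}_{X/S}$. On every fibre it matches the idempotent induced by the projection with the one induced by its Mukai vector \cite[Thm.~1.2]{MacSte}. Hence it also matches their images as vector bundles.

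By Griffiths' curvature formula \cite{Gri}, every step of the Hodge filtration of a polarisable variation over a complete curve has nonnegative degree, and the degree is zero if and only if that step is a flat subbundle. The smallest nonzero step of $V_0$ (for $d$ even) or of $V_1$ (for $d$ odd) is $\lambda$.

\begin{corollary}
In this situation, suppose that the fibres of $\cC$ have $\HH^1 = 0$.
\begin{enumerate}
\item[(i)] If $d = 2$ and the period map of $V_0$ is not constant, then every fibre has the Hochschild cohomology algebra of a K3 surface.
\item[(ii)] If $d = 3$ and $\chi > -24$, then $\lambda$ is a flat subbundle of $V_1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The Hodge filtration of $V_0$ has two proper nonzero steps, namely $\lambda$ and its orthogonal with respect to a polarisation. If $\lambda$ were flat, both would be, and the period map would be constant. So $\deg \lambda > 0$, and Theorem \ref{noether} applies.

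(ii) Here $\HH_2 \simeq \HH^1 \otimes \lambda = 0$, so \eqref{mainformula} can be written as
\[
(\chi + 24) \deg \lambda = -12\,(\deg \lambda + \deg \HH_1).
\]
The bracket on the right is the degree of a step of the Hodge filtration of $V_1$, hence nonnegative. As $\chi + 24 > 0$ and $\deg \lambda \geq 0$, we conclude that $\deg \lambda = 0$.
\end{proof}

For $\cC = \Perf(X)$, statement (ii) recovers the obstruction to complete families of Calabi-Yau threefolds found in \cite{FanLu}.

\subsection{Families of varieties}

Let $\cC = \Perf(X)$ and write $H^{p,q} := R^q f_* \Omega^p_{X/S}$. Then $\HH_n = \bigoplus_{p-q=n} H^{p,q}$ and $\deg H^{q,p} = -\deg H^{p,q}$. So \eqref{symmetricform} is exactly \eqref{classical}. We close with two cases in which the formula can be checked by hand.

For a family of abelian surfaces, $\chi = 0$. Both $H^{1,0}$ and $H^{2,1}$ have degree $\deg \lambda$, so the left-hand side of \eqref{mainformula} is $12\,(-2\deg\lambda + 2\deg\lambda) = 0$.

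For the Hilbert squares of a family of K3 surfaces whose Hodge line bundle has degree $\ell$, one has $\chi = 324$ and $\deg \lambda = 2\ell$. The odd Hochschild homology vanishes, and $\HH_2 = H^{2,0} \oplus H^{3,1} \oplus H^{4,2}$ has degree $\ell + 21\ell + \ell = 23\ell$. Indeed,
\[
12\,(2 \cdot 23\ell + 4 \cdot 2\ell) = 648\,\ell = 324 \cdot 2\ell .
\]

\end{document}
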